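\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{obs}[lemma]{Observation}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{defn}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{A Deterministic Logspace Algorithm for Maximal Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a maximal matching of an arbitrary graph on $n$ vertices can be computed deterministically in $O(\log n)$ space, and hence in polynomial time. To our knowledge, the best previous bound for general graphs was $O(\log^2 n)$ space, which follows from Luby's parallel algorithm (1986). The proof has two main ingredients, and each uses only $O(\log\Delta)$ bits of memory on a graph of maximum degree $\Delta$. The first computes a fractional matching that is maximal up to a polynomially small error. The second rounds it with polynomially small loss.
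\end{abstract}

\section{Introduction}

A logspace algorithm has read-only access to its input and can remember only a constant number of vertices. It cannot store its own output, so it must recompute a decision whenever it needs that decision again. Even simple greedy procedures are difficult in this model.

Maximal matching is a basic example. The greedy algorithm needs one bit per vertex, and it gives the standard $2$-approximations for vertex cover and maximum matching. We ask whether a maximal matching can be found in logarithmic space.

Luby's parallel algorithm \cite{Luby} gives $O(\log^2n)$ space, and we know of no better bound for general graphs. Datta, Kulkarni and Mukherjee \cite{DKM} gave logspace approximation schemes for maximum matching in bounded-degree and planar graphs. For vertex cover, Biswas, Raman and Saurabh \cite{BRS} obtained ratio $2$ in $O(\Delta\log n)$ space and ratio $O(n^\epsilon)$ in logarithmic space. Maximum matchings can be found in logarithmic space with the help of a catalytic tape of polynomial size \cite{AM,CDKMS}. The recent distributed algorithm of Brandt, Latypov and Schneider \cite{BLS} takes a nearly logarithmic number of rounds, but its vertices run exhaustive searches on large neighborhoods. The recently announced equality $\mathsf L=\mathsf{BPL}$ \cite{BPL} concerns random bits that are read once, whereas recomputing a matching rereads them, and we do not use it.

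We give a deterministic algorithm with $O(\log n)$ space. Its basic step lowers the maximum degree from $\Delta$ to $\sqrt\Delta$ using $O(\log\Delta)$ bits, random bits included, and fails at any given vertex with probability at most $1/\Delta$. We repeat this step at all degree scales concurrently, and rebuild the graph of each scale at regular intervals. A vertex of high degree obstructs many others, but it is so unlikely to survive that its expected effect is small. The whole algorithm uses $O(\log n)$ random bits, so we can try all their values.

The basic step first computes a fractional matching by a process in which edges speed up until an endpoint is nearly exhausted. It then rounds this solution in $O(\log\Delta)$ stages, each of which costs only $O(1)$ bits. This is possible because the unmatched vertices are pushed into sets chosen in advance. Inside these sets, being unmatched is an event of constant probability, and a constant number of expander steps makes two such events nearly independent.

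Several ingredients come from earlier work. Degree reduction and the rounding of fractional matchings are standard in distributed computing \cite{BEPS,Fischer}. Kapralov et al.\ \cite{KMNT} estimate fractional matchings by recursive sampling. Our alternation of powering and zig-zag products is Reingold's \cite{Reingold}, and recycling a seed along an expander follows Impagliazzo, Nisan and Wigderson \cite{INW}. Pushing a leftover into a shrinking sequence of random sets is the idea of iterative absorption \cite{GKLO}. Our trimming step is a form of the equalizing coin flip \cite{MR}. Running all scales concurrently resembles the threads of Chong, Han and Lam \cite{CHL}.

Section~\ref{sec:main} derives the logspace algorithm from its two ingredients. The fractional algorithm is in Section~\ref{sec:frac} and the rounding algorithm is in Section~\ref{sec:round}. Section~\ref{sec:disc} discusses maximal independent sets.

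\section{$O(\log n)$ space deterministic algorithm}\label{sec:main}

A matching is \emph{maximal} if every edge has a matched endpoint. The input is a simple graph $G=(V,E)$, and logarithms have base $2$. We prove the following.

\begin{theorem}\label{thm:main}
A maximal matching of a graph on $n$ vertices can be computed deterministically in $O(\log n)$ space.
\end{theorem}

Our subroutines may have too little memory to hold the name of a vertex, so we use the following model for them.

\begin{defn}
A \emph{walker} is a machine with one pebble on a graph in which the edges at each vertex are numbered by ports. It can read the degree and the local data at the pebble. It can also move the pebble through a port, and it then learns the return port. Its \emph{memory} includes its random seed but not the position of the pebble. It \emph{computes} a function on vertices or edges if, started at a vertex or port, it finds the value there and restores the pebble and the seed. \emph{Labels} are strings on the vertices that are different for any two vertices within distance two.
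\end{defn}

A walker can simulate a graph that is defined locally from its input graph. If a second walker runs on the simulated graph, the two memories add. The basic step is the next lemma.

\begin{lemma}\label{lem:phase}
Let $\Delta$ be a sufficiently large power of $2^{32}$. On a graph with maximum degree at most $\Delta$ and labels of $O(\log\Delta)$ bits, a randomized walker with $O(\log\Delta)$ memory computes a matching with the following property. For each vertex, the probability that it is unmatched and has more than $\sqrt\Delta$ unmatched neighbors is at most $1/\Delta$.
\end{lemma}

We need two small tools to deduce Theorem~\ref{thm:main}. The first is Linial's color reduction \cite{Linial}.

\begin{fact}\label{fact:label}
If the maximum degree is at most a large number $d$ and the labels have $\ell\le d$ bits, then a walker with $O(\ell+\log d)$ memory computes labels of at most $8\log d$ bits.
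\end{fact}

Indeed, read each label as a polynomial of degree less than $\ell$ modulo a prime in $(d^2\ell,2d^2\ell]$. A vertex takes the first point at which its polynomial differs from those of all other vertices within distance two. Its new label is that point together with the value there.

\begin{obs}\label{obs:stack}
Suppose that recursive procedures have integer ranks in a range of length $T$. Suppose that a procedure of rank $t$ calls only ranks $s<t$, and retains $O(t-s)$ bits during such a call. Then the stack has $O(T)$ bits.
\end{obs}

The bound telescopes. The current rank is kept in one shared register, and each stack frame records $t-s$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d_k=2^{\beta2^k}$, where $\beta$ is a large constant multiple of $32$, and let $d_{-1}=0$. Let $L$ be the least integer with $d_L\ge n$, and put $A=nd_L^8$. Choose a multiple $T=O(\log n)$ of $2^L$ with $2^T>A$.

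Consider the dyadic intervals $I=[s,s+2^k)\subseteq[0,T)$ of \emph{level} $k\le L$. Each of them produces a matching. Let $U_t$ be the set of vertices not matched by any interval that ends by time $t$, with $U_t=V$ for $t\le0$. The interval $I$ works as follows.
\begin{enumerate}
\item It builds an induced subgraph $H_I$ of $G$, using the earlier time $b(I)=s-2\cdot2^k$. At level $L$, let $H_I=G[U_{b(I)}]$. Otherwise let $P$ be the parent of $I$, and keep the vertices of $H_P$ that lie in $U_{b(I)}$ and are not locked by $P$.
\item It \emph{locks} every vertex of degree more than $d_{k-1}$ in $H_I$, together with its neighbors in $H_I$.
\item It applies Lemma~\ref{lem:phase} with $\Delta=d_k$ to the graph induced by its locked vertices that lie in $U_s$.
\end{enumerate}
The graph $H_I$ has maximum degree at most $d_k$. Starting from the vertex names, Fact~\ref{fact:label} gives it labels of $8\log d_k$ bits. At level $0$ the degrees and labels are bounded, and in step 3 we instead compute a maximal matching greedily in the order of the label pairs. This takes $O(1)$ memory. Intervals that overlap in time lock disjoint sets, so the union of all the matchings is a matching.

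The seed has $O(1)$ bits for each unit of time, and $I$ uses the bits of its own time span. Different levels therefore share bits. However, the input of step 3 depends only on bits before time $s$, so it is independent of the bits used by $I$.

\emph{Progress.} Let $h_k(t)$ be the expected number of vertices of $U_t$ with more than $d_{k-1}$ neighbors in $U_t$. It is nonincreasing in $t$. Consider a vertex $v$ counted by $h_k$ at the end $t=s+2^k$ of $I$. Let $S$ consist of $v$ and its neighbors in $U_s$.

If $S$ lies in $H_I$, then $I$ locks all of $S$, and step 3 has failed at $v$. Otherwise a proper ancestor of $I$ locks a vertex of $S$. Let $Q$ be the highest such ancestor, and let $j$ be its level. Then $S$ lies in $H_Q$. So $v$ is within distance two, in $H_Q$, of a vertex counted by $h_j(b(Q))$. With $Q_j$ denoting the ancestor at level $j$, we get
\[
h_k(t)\le \frac{h_k(s)}{d_k}+\sum_{j>k}3d_j^2\,h_j(b(Q_j)),\qquad b(Q_j)\ge t-3\cdot2^j .
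\]
We claim that $h_k(t)\le A2^{-t}d_k^{-8}$ whenever $2^k$ divides $t$. This is trivial for $t\le0$. For $t>0$, induction on $t$ gives
\[
h_k(t)\le A2^{-t}\Big(2^{2^k}d_k^{-9}+\sum_{j>k}d_j^{-5}\Big)\le A2^{-t}d_k^{-8},
\]
because $d_{k+1}=d_k^2$. Hence $h_0(T)<1$, and some seed gives a maximal matching.

\emph{Space.} Give rank $t$ to the test for membership in $U_t$. Give rank $s-2^k$ to the procedure that tests membership in $H_I$, moves along its edges and computes its labels.

The procedure for $H_I$ retains $O(2^k)$ bits. It calls only $U_{b(I)}$ and $H_P$, whose ranks are at most $s-2\cdot2^k$. The test for $U_t$ first calls $U_{t-1}$, retaining $O(1)$ bits. It then runs steps 2 and 3 for each interval $I$ that ends at $t$. This retains $O(2^k)$ bits and calls only $H_I$ and $U_s$, whose ranks are at most $t-2^k$.

By Observation~\ref{obs:stack}, the stack has $O(\log n)$ bits, as do the pebble and the seed. We try all seeds until $U_T$ contains no edge, and output the corresponding matching.
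\end{proof}

It remains to prove Lemma~\ref{lem:phase}. It follows from two theorems, which are proved in the next two sections. For edge weights $x$, the \emph{load} of a vertex is $x(v)=\sum_{e\ni v}x_e$.

\begin{theorem}\label{thm:frac}
Let $2\le N\le\Delta$ be powers of two. On a graph of maximum degree at most $\Delta$, a deterministic walker with $O(\log\Delta)$ memory computes dyadic weights $0\le x_e\le1/N$ with all loads at most $1$. Every edge has either $x_e\ge1/(2N)$ or an endpoint of load at least $1-1/N$.
\end{theorem}

\begin{theorem}\label{thm:round}
Let $N$ be a large power of $2^8$. Suppose that a graph has maximum degree $N^{O(1)}$, labels of $O(\log N)$ bits, and dyadic weights $0\le x_e\le1/N$ of $O(\log N)$ bits with all loads in $[1-1/N,1]$. Then a randomized walker with $O(\log N)$ memory computes a matching that misses any given vertex with probability $N^{-\Omega(1)}$.
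\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Apply Theorem~\ref{thm:frac} with $N=\Delta^{1/4}$, and call an edge \emph{thick} if $x_e\ge1/(2N)$. Take $N+1$ copies of the weighted graph, and append the number of the copy to each label. For each $v$ with $x(v)<1-1/N$, join its copies by a clique with weights $(1-x(v))/N$. Apply Theorem~\ref{thm:round} and keep the matching edges inside the first copy. An edge that is not thick has an endpoint without clique edges, so it remains uncovered with probability $N^{-\Omega(1)}$.

Repeat this $r$ times on the unmatched vertices, with independent seeds. For a large constant $r$, the probability that a given edge remains uncovered and is never thick is at most $\Delta^{-2}$. At most $2rN\le\sqrt\Delta$ edges at a vertex are ever thick. A union bound over the edges at the vertex finishes the proof.
\end{proof}

Logspace functions can be computed in logarithmic time on an EREW PRAM with polynomially many processors \cite{KR}, so we also obtain the following.

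\begin{cor}
A maximal matching can be computed deterministically in $O(\log n)$ time on an EREW PRAM with polynomially many processors.
\end{cor}

\section{$O(\log\Delta)$ memory fractional algorithm}\label{sec:frac}

We prove Theorem~\ref{thm:frac}. For a regular undirected multigraph, $\lambda$ denotes the norm of its random walk operator on functions of mean zero. We use two known results.

\begin{fact}[Margulis and Gabber--Galil, see {\cite[Theorem 8.2]{HLW}}]\label{fact:exp}
There are eight explicit invertible affine maps of $\Z^2$, closed under inversion, that define a graph with $\lambda\le5\sqrt2/8$ on $(\Z/m)^2$ for every $m$.
\end{fact}

\begin{fact}[\cite{RVW}]\label{fact:zigzag}
Let $X$ be $M$-regular, and let $Y$ be $d$-regular on $[M]$. Their zig-zag product is $d^2$-regular on $V(X)\times[M]$ and has $\lambda\le\lambda(X)+\lambda(Y)+\lambda(Y)^2$. A move in it consists of a move in $Y$, a move in $X$ and a move in $Y$.
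\end{fact}

\subsection{The process}

Each vertex is a \emph{constraint} of capacity $1$, and each edge has a private constraint of capacity $1/N$. So every edge belongs to three constraints.

We split the edges into \emph{wires}. The wires of generation $0$ are the edges. Every wire of generation $t$ adds
\[
\omega_t=(16\Delta N)^{-1}(2M)^{-t}
\]
to the weight of its edge, where $M$ is a constant fixed below. The wire then decides whether to \emph{brake}. It has $M$ children if it brakes and $4M$ children otherwise. Thus its contribution is multiplied by a factor of $1/2$ or $2$. We run generations $0,\dots,T-1$, where $T$ is a large constant multiple of $\log\Delta$.

The wires of one generation that belong to a constraint form its \emph{cloud}.

\begin{lemma}\label{lem:cloud}
For suitable constants $D$ and $M$, each cloud carries a $D$-regular graph with $\lambda\le1/2$. A move in generation $0$ takes $O(\log\Delta)$ memory. A move in generation $t+1$ takes $O(1)$ moves and braking queries in generation $t$, and $O(1)$ extra bits.
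\end{lemma}

\begin{proof}
Let $D=64^r$ for a large constant $r$, and let $M=(4D)^{128}$. For an initial cloud of size $m$, take the graph of Fact~\ref{fact:exp} on $\lceil\sqrt m\rceil^2\le4m$ vertices. Identify vertices whose numbers agree modulo $m$, and add loops up to degree $64$. The resulting walk is lazy and has spectral gap at least $(8-5\sqrt2)/64$. Take its $r$th power.

For the next generation, replace each wire by one node if it brakes and by four nodes otherwise. The first node inherits the $D$ old edges. In a group of four, join every two nodes by $D/4$ edges. Add loops up to degree $4D$.

Let $f$ be a function on the nodes, and let $\bar f$ be its mean on the first nodes. Let $\mathcal E_1$ and $\mathcal E_2$ be the sums of $(f(a)-f(b))^2$ over the old and the new edges. Comparing each node with the first node of its group gives
\[
\sum_a(f(a)-\bar f)^2\le 8\cdot\frac2D\,\mathcal E_1+2\cdot\frac4D\,\mathcal E_2\le\frac{16}D(\mathcal E_1+\mathcal E_2).
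\]
So this lazy walk has gap at least $1/64$. Its $128$th power is $M$-regular and has $\lambda\le1/4$. A power of the graph of Fact~\ref{fact:exp} is $\sqrt D$-regular on $[M]$ with $\lambda\le1/8$. By Fact~\ref{fact:zigzag}, the zig-zag product of these two graphs is the required graph on the children.
\end{proof}

Fix a constraint. Let $y_t$ be its remaining capacity before generation $t$, and let $R_t$ be the total contribution of its cloud in generation $t$. Put $u_t=y_t/R_t$ and $\gamma_t=R_{t+1}/R_t$. Then $\gamma_t\in[1/2,2]$ is the average of the factors over the cloud, and
\[
u_0\ge16,\qquad u_t=1+\gamma_tu_{t+1}.
\]
We want the wires to brake when $u_t$ is small. A wire estimates $u_t$ from the earlier values $\gamma_s$, using more precision for older values.

For a wire $w$ of generation $s$ and $j\ge1$, let $\hat\gamma_j(w)$ be the average factor at the ends of all walks of length $400j$ from $w$ in the cloud. Over the cloud, its root mean square distance from $\gamma_s$ is at most $2^{-400j}$. Say that $w$ has a \emph{$j$-jump} if
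\[
|\hat\gamma_j(w)-\hat\gamma_{j+1}(w)|>2^{-10j}.
\]
By Chebyshev's inequality, at most a $2^{-700j}$ fraction of the cloud has a $j$-jump. The values $\hat\gamma_j(w)$ converge to $\gamma_s$. So if $w$ has no $i$-jump with $i\ge j$, then $|\hat\gamma_j(w)-\gamma_s|\le2\cdot2^{-10j}$.

Now let $w$ have generation $t$, and let $w_s$ be its ancestor in generation $s$. Put $\theta_0=12$. For $j=1,\dots,t$, let $\theta_j$ be $1+\hat\gamma_j(w_{t-j})\theta_{j-1}$, rounded down to a multiple of $2^{-10j}$. With respect to the fixed constraint, the wire is
\begin{itemize}
\item \emph{alarmed} if $u_0\le\theta_t$;
\item \emph{misled} if some $w_s$ has a $j$-jump with $s<t\le s+j$;
\item \emph{muted} if some $w_s$ has a $j$-jump with $s+j<t\le s+101j$.
\end{itemize}
A wire brakes exactly when it is alarmed and not muted for at least one of its three constraints. Being misled is used only in the analysis. Muting prevents bad estimates from slowing down the same edge all the time.

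\subsection{Analysis}

\begin{obs}\label{obs:alarm}
A wire of generation $t$ that is not misled is alarmed if $u_t\le11$, and is not alarmed if $u_t\ge13$.
\end{obs}

\begin{proof}
We have $\theta_j\le13\cdot2^j$. Hence $u_{t-j}-\theta_j=\gamma_{t-j}(u_{t-j+1}-\theta_{j-1})+e_j$, where $|e_j|\le14\cdot2^{-9j}$. Therefore $(u_0-\theta_t)/\prod_{s<t}\gamma_s$ differs from $u_t-12$ by at most $\sum_j2^j|e_j|<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
\emph{Feasibility.} The fraction of a cloud that descends from a given set of wires grows by a factor of at most $4$ per generation. So the fraction that is misled or muted is at most
\[
\sum_{j\ge1}101j\cdot4^{101j}\cdot2^{-700j}\le1/12 .
\]
If $4\le u_t\le11$, all other wires brake. Then $\gamma_t\le5/8$ and $u_{t+1}\ge24/5$. If $u_t>11$, then $u_{t+1}\ge5$. Thus $u_t\ge4$ at all times, and no capacity is exceeded.

\emph{Saturation.} Fix an edge. Follow a random line of its descendants by choosing a uniform child in each generation. Let $k$ be the number of times the line brakes. The contribution of the edge in generation $T$ would be $\omega_0\E[2^{T-2k}]$, and this is at most $1$. Hence
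\[
\Pr[k\le T/4]\le2^{-T/2}/\omega_0\le1/4 .
\]
The line visits any given wire of generation $s$ with probability at most $M^{-s}$, and a cloud of that generation has at most $\Delta(4M)^s$ wires. So the probability that the line meets a $j$-jump with $j\ge T/100$, for any of its three constraints, is at most $6T\Delta4^T2^{-7T}\le1/4$.

Choose a line for which neither event occurs. One of its three constraints makes it brake more than $T/12$ times. Call such a time $t$ \emph{false} if $u_t\ge13$ for this constraint. At a false time, the line is misled and not muted.

Take the first false time $t$, and a $j$-jump of $w_s$ with $s<t\le s+j$. The segment $[t,s+101j]$ has length at least $100j$. It contains at most $j$ false times, since the line is muted after time $s+j$. Continue with the first false time after this segment. The segments are disjoint, and only the last can extend beyond $T$. So there are at most $T/100+T/100$ false times.

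Consequently $u_t<13$ at least $T/16$ times, and each time $y_{t+1}\le(12/13)y_t$. At the end, at most a $1/N$ fraction of the capacity of this constraint remains, as required.

\emph{Memory.} The name of a wire consists of its edge and $O(T)$ further bits. We keep it in one shared register. Give rank $t$ to moves and braking queries in generation $t$. Moves are covered by Lemma~\ref{lem:cloud}.

A braking query accesses generation $t-i$ only to compute estimates $\hat\gamma_j$ with $j\le i$. During such an access it retains the last $i$ child numbers, a walk with its return ports, and a constant number of values of $O(i)$ bits. This is $O(i)$ bits in total. The final comparison with $u_0$ makes no recursive call. By Observation~\ref{obs:stack}, the memory is $O(T)$. Finally, we obtain $x_e$ by enumerating the descendants of $e$.
\end{proof}

\section{$O(\log N)$ memory randomized rounding algorithm}\label{sec:round}

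We prove Theorem~\ref{thm:round}. We first solve an easier problem in which one side has spare capacity. We use it to rewrite the fractional matching as a \emph{plan}, in which every piece of weight is assigned a time. We then execute the plan.

All hash functions are random polynomials of degree at most three over a field of characteristic two. On keys and values of $\ell$ bits, they are $4$-wise independent and use $O(\ell)$ bits of seed and memory. Unless stated otherwise, the key of a vertex is its label, and the key of an edge is its pair of labels.

A \emph{word} is a sequence of the maps of Fact~\ref{fact:exp}. We apply words to bit strings by reading a string as a pair of integers modulo a power of two. A word can be applied in place and undone. Let $\sigma$ be uniform, and let $g,g'$ be independent uniform words of length $q$. Conditioning on $\sigma$ and using Fact~\ref{fact:exp} gives
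\begin{equation}\label{eq:cov}
|\Cov(f(g\sigma),f'(g'\sigma))|\le(5\sqrt2/8)^{2q}\sqrt{\Var f\,\Var f'} .
\end{equation}
The same bound holds for a pair of strings when each string receives its own word.

\subsection{A randomized algorithm for matching with slack}

\begin{lemma}\label{lem:slack}
Let $C_0=2^{12}$ and let $d$ be a large power of two. Suppose that a bipartite graph has right degrees at most $d$, left degrees $d^{O(1)}$ and labels of $O(\log d)$ bits. A randomized walker with $O(\log d)$ memory computes a matching that uses each edge with probability at most $1/d$, and misses each left vertex of degree at least $C_0d$ with probability $d^{-\Omega(1)}$.
\end{lemma}

\begin{proof}
Let $D_0$ be a large constant. Define $d=d_r>\dots>d_0$, where $d_k$ is the least power of two that is at least $\sqrt{d_{k+1}}$, and $D_0\le d_0<D_0^2$. Put
\[
\delta_k=2^{-k-1},\qquad \epsilon_k=2^{-2^k-k-9}.
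\]
Both numbers are at least $d_k^{-1/20}$, and $\epsilon_r=d^{-\Omega(1)}$.

An instance of level $k$ has right degrees at most $(1+\delta_k)d_k$ and left degrees exactly $(1-\delta_k)C_0d_k$. Deleting left vertices of small degree and surplus edges turns the input into an instance of level $r$. We show by induction that at level $k$ each left vertex is missed with probability at most $\epsilon_k$, and each edge is used with probability at most $(1-\delta_k)/d_k$.

At level $0$, each left vertex picks an edge by hashing, and keeps it if nobody else picks the same right vertex. It fails with probability at most $3/C_0\le\epsilon_0$. Each edge is picked with probability $2/(C_0d_0)$.

Now consider level $k+1$. Write $D=d_{k+1}$, $\delta=\delta_k$, $\epsilon=\epsilon_k$ and $\eta=\delta/8$.

\emph{First stage.} Hash the vertices into $D/d_k\ge d_k/2$ parts, and \emph{reserve} each right vertex with probability $\eta$. Keep the edges inside the parts whose right ends are not reserved. Delete the right vertices whose degree is too large for level $k$, then the left vertices whose degree is too small, and then surplus edges.

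Before the deletions, the expected degrees are at most $(1+\delta/2)d_k$ on the right and at least $(1-5\delta/8)C_0d_k$ on the left. Given that an edge is kept, its right end is deleted with probability $O(1/(\delta^2d_k))$, by Chebyshev's inequality. By the inequalities of Chebyshev and Markov, a left vertex is then deleted with probability $O(1/(\delta^3d_k))\le d_k^{-1/2}$.

Shorten the labels by Fact~\ref{fact:label} and solve each part at level $k$. Part $p$ uses the seed $g_p\sigma$. Here $\sigma$ is one uniform seed, and the $g_p$ are pairwise independent words of length $O(\log d_k)$. By \eqref{eq:cov}, once the partition is fixed, events in different parts have covariance at most $1/d_k$.

Call a right vertex \emph{crowded} if more than $6\epsilon D$ of its at most $2D$ neighbors are now unmatched. More than $2\epsilon D$ of them were deleted with probability at most $d_k^{-1/2}/\epsilon$. Given the partition, the number of the other unmatched neighbors has mean at most $2\epsilon D$. Its conditional variance has expectation $O(D^2/d_k)$, since two neighbors share a part with probability $O(1/d_k)$. So a right vertex is crowded with probability at most $d_k^{-1/3}$.

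\emph{Second stage.} A left vertex has fewer than $\eta D$ reserved neighbors with probability at most $d_k^{-1/2}$. Every other unmatched left vertex picks one of its first $\eta D$ reserved neighbors by a new hash function. It keeps this neighbor if there is no collision.

A left vertex reaches this stage with probability at most $2\epsilon$. At a neighbor that is not crowded, a collision has probability at most $6\epsilon/\eta$. So the failure probability is at most
\[
\frac{12\epsilon^2}{\eta}+\frac{C_0d_k^{-1/3}}{\eta}+d_k^{-1/2}\le\frac{16\epsilon^2}\eta=\epsilon_{k+1}.
\]
An edge is used with probability at most $(1-\delta)/D+2\epsilon/(\eta D)\le(1-\delta_{k+1})/D$.

Level $k+1$ adds $O(\log d_{k+1})$ bits to the memory of level $k$. The sum is $O(\log d)$.
\end{proof}

\subsection{A static plan}

A plan is a collection of weighted \emph{arcs}. A \emph{real} arc runs along an edge of the graph. A \emph{dummy} arc leads to a new private vertex. Each arc has a \emph{time} $t$ and a \emph{scale} $a$. It will be decided at time $t$ from the state at time $t-a$.

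\paragraph{Parameters.} The \emph{ages} are $2,3,4,6,9,\dots$, where the age after $\alpha$ is $\alpha'=\lfloor3\alpha/2\rfloor\ge4\alpha/3$. Put
\[
\kappa=2^{-20},\qquad\rho=2^{-72},\qquad n_0=128\rho^{-4},\qquad C_\alpha=2^{37}4^\alpha .
\]
For every age we have
\begin{equation}\label{eq:rho}
C_\alpha\rho^{\alpha/3}\le1/10 .
\end{equation}
Let $J=\lfloor c\log N\rfloor$ for a small constant $c>0$. The constants in the terms $2^{O(J)}$ below do not depend on $c$, so we may assume that each such term is at most $N^{1/100}$. Put
\[
\tau_j=(2n_0+2)\log N+8n_0j,\qquad T=\tau_J+2n_0=O(\log N).
\]
The \emph{active} times are the times $2m\log N$ for $1\le m\le n_0$, and all times in $(\tau_0,T]$. There are $O(J)$ of them.

An \emph{address} has a digit in $\Z/8$ at each active time, and the digit $0$ at the other times in $[1,T]$. Each vertex will receive an address. A \emph{$t$-block} is a class of vertices whose addresses agree at all times after $t$. The blocks form a tree with at most eight children per node, and its root is the unique $T$-block.

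\paragraph{Parts and types.} A hash function $g$ divides the vertices into $\sqrt N$ \emph{parts}. Put $x'_e=(1-N^{-1/8})\sqrt N x_e$ on the edges inside parts, and $x'_e=0$ elsewhere. Then set $x'$ to zero around every vertex whose load exceeds $1$. Given that an edge lies inside a part, it is set to zero with probability $O(N^{-1/4})$, by Chebyshev's inequality. Hence
\begin{equation}\label{eq:xprime}
x'_e\le N^{-1/2},\qquad x'(v)\le1,\qquad \E\,x'(v)\ge1-O(N^{-1/8}).
\end{equation}

Each part has its own seed of $O(\log N)$ bits, and these seeds are $4$-wise independent. The seed of a part supplies the following independent objects.
\begin{itemize}
\item A hash function gives each vertex a shell, a role and a uniform preliminary address, independently of one another. The \emph{shell} is $j\in\{1,\dots,J\}$ with probability $2^{-\min(j,J-1)}$. The \emph{role} is $A_\alpha$ with probability $\kappa2^{-\alpha}$ for each age $\alpha\le J$. It is $B_i$ with probability $1/16$ for each $i=1,\dots,8$, and it is $B_0$ otherwise. We speak of $A$-vertices and $B$-vertices.
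\item A hash function \emph{samples} each edge of the part with probability $\sqrt Nx'_e$.
\item A seed is provided for Lemma~\ref{lem:slack}.
\item One uniform shift is added to all preliminary addresses of the part. This gives the addresses.
\end{itemize}

\paragraph{Sparse arcs.} These arcs come in groups. A group has a set of sources, a set of targets, a time $t$, a scale $a$ and two integers $K,C$. Each source sends $K$ arcs, and each target receives at most $KC$.
\begin{itemize}
\item There is a group of \emph{drain arcs} for each shell $j$ and age $\alpha$ with $j+\alpha\le J$. The sources are all vertices of shell $j$. The targets are the vertices of role $A_\alpha$ in shell $j+\alpha$. Here
\[
t=\tau_{j+\alpha},\qquad a=\alpha n_0,\qquad K=4^a,\qquad C=C_\alpha,
\]
and each arc has weight $(\rho^\alpha-\rho^{\alpha'})/K$.
\item There is a group of \emph{bulk arcs} for each shell $j$ and each $1\le m\le n_0$. The sources are the $A$-vertices of shell $j$. The targets are the vertices of shell $j$ with role $B_i$, where $1\le i\le8$ and $i\equiv m\pmod 8$. Here $t=\tau_j+2m$ and $a=K=C=1$. The arc from $v$ has weight $(1-\rho^2-\iota_v)/n_0$, where $\iota_v$ is the total weight of the drain arcs entering $v$. By \eqref{eq:rho}, $\iota_v\le1/10$.
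\end{itemize}

To construct a group, assign distinct nonzero codes in $(\Z/8)^a$ to the pairs $(k,q)\in[K]\times[C]$. For each $k$, form a bipartite graph between the sources and the \emph{slots} $(v,q)$, where $v$ is a target and $q\in[C]$. Join $u$ to $(v,q)$ if $uv$ is sampled, and the address of $v$ minus the address of $u$ is zero after time $t$ and equals the code of $(k,q)$ on the times $(t-a,t]$.

Let $p_S$ and $p_X$ be the probabilities of being a source and a target, and let $\pi$ be the probability of one such address relation. Put $\mu=\sqrt Np_S\pi\ge N^{1/4}$, and let $d\in[2\mu,4\mu)$ be a power of two. Delete the slots of degree more than $d$, and apply Lemma~\ref{lem:slack} in each part. If $u$ is matched to $(v,q)$, its $k$th arc goes to $v$. Otherwise its $k$th arc is a dummy.

The construction uses only differences of addresses within a part, so it does not depend on the shifts. The ends of a real arc lie in the same $t$-block and in different $(t-a)$-blocks. The arcs of a group that enter one target come from distinct $(t-a)$-blocks.

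\begin{lemma}\label{lem:sparse}
The expected weight of the dummy sparse arcs at any vertex is $N^{-\Omega(1)}$. Given $g$, the expected weight $\bar s_e$ of the sparse arcs along an edge $e$ is at most $x'_e/4$.
\end{lemma}

\begin{proof}
In every group, $32C_0p_S\le Cp_X\le64C_0p_S$. Fix $g$. The expected degree of a slot is at most $\mu$. So, given that one of its edges is present, a slot is deleted with probability $O(1/\mu)$.

A source $u$ with $x'(u)\ge1/2$ has expected degree at least $16C_0\mu\ge4C_0d$. By the inequalities of Chebyshev and Markov, it retains degree at least $C_0d$ except with probability $O(1/\mu)$. Together with \eqref{eq:xprime} and Lemma~\ref{lem:slack}, this proves the first claim.

Suppose that each source of a group sends total weight at most $W$. The expected weight that the group puts on $e$ in one direction is at most
\[
W\cdot C\,p_Sp_X\pi\sqrt Nx'_e/d\le32C_0Wp_Sx'_e .
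\]
The sum of $Wp_S$ is at most $\kappa/2$ over the bulk groups and at most $2\rho^2$ over the drain groups. Finally, $64C_0(\kappa/2+2\rho^2)\le1/4$.
\end{proof}

Let $z_v$ be $\rho^2$ plus the weight of all sparse arcs at $v$ other than its outgoing drain arcs. Then $z_v=1$ for an $A$-vertex, and $z_v\le1/8+\rho^2$ for a $B$-vertex. Let $s_v\le z_v$ be the weight of the real sparse arcs at $v$. In shell $j$, the outgoing drain arcs fall short of total weight $\rho^2$ by at most $\rho^{J-j}$, which has expectation $O(2^{-J})$. Hence
\begin{equation}\label{eq:zs}
\E[z_v-s_v]=N^{-\Omega(1)} .
\end{equation}

\paragraph{Dense arcs.} We supply the missing weight $1-z_v$ at each $B$-vertex in $n_0$ equal portions.

\begin{lemma}\label{lem:dense}
For each time $t=2m\log N$ with $1\le m\le n_0$, we can add \emph{dense arcs} of time $t$ and scale $\log N$ with total weight exactly $(1-z_v)/n_0$ at every vertex $v$. The ends of a real dense arc lie in the same $t$-block and in different $(t-1)$-blocks. The expected weight of the dummy dense arcs at any vertex is $N^{-\Omega(1)}$.
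\end{lemma}

\begin{proof}
Let $b_v$ indicate that $v$ is a $B$-vertex, and let $p=\E b_v\ge1-\kappa$. Put $\bar s(v)=\E[s_v\mid g]\le1/4$. Split $1-z_v$ into two quotas,
\[
q_v=\frac{b_v}{p}\Big(\frac12-\bar s(v)\Big),\qquad h_v=1-z_v-q_v .
\]
Both are zero at an $A$-vertex and lie in $[1/4,1]$ at a $B$-vertex. Moreover,
\begin{equation}\label{eq:h}
\E[h_v\mid g]=\tfrac12-\E[z_v-s_v\mid g]\le\tfrac12 .
\end{equation}
Let $\chi_e$ be the indicator of the required block relation between the ends of $e=uv$, divided by its probability for uniform addresses. Thus $\chi_e\le2^{O(J)}$. Define two nonnegative weightings,
\[
f_e=\Big(\frac{x'_e}2-\bar s_e\Big)\frac{b_ub_v\chi_e}{p^2}\quad\text{inside parts},\qquad
f'_e=2x_eh_uh_v\chi_e\quad\text{between parts}.
\]

Condition on $g$ and on the role and address of $v$. The terms of $f(v)$ are pairwise independent. Their sum has mean $q_v-b_v(1-x'(v))/(2p)$ and variance at most $2^{O(J)}N^{-1/2}$.

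Next condition on $g$ and on the seed of the part of $v$. For a neighbor $u$ in another part, the shift of that part makes $\chi_{uv}$ independent of $h_u$. So $f'(v)$ has mean $2h_v\sum_ux_{uv}\E[h_u\mid g]$, where the sum is over the neighbors in other parts. By \eqref{eq:h}, this is at most $h_v$. Different parts contribute pairwise independently. Hence the variance is at most $2^{O(J)}\sum_P(\sum_{u\in P}x_{uv})^2$, summed over the parts $P$. Its expectation over $g$ is at most $2^{O(J)}N^{-1/2}$.

In both cases, the expected excess of the load over its quota is at most $2^{O(J)}N^{-1/4}$. For $f$, this holds given any $g$. By \eqref{eq:xprime}, \eqref{eq:zs} and \eqref{eq:h}, the expected shortfall is $N^{-\Omega(1)}$ in both cases.

In each weighting, multiply every edge by $\min(1,\text{quota}/\text{load})$ for both of its ends. Each factor is at least $1$ minus four times the excess at that end. We have $f_e\le2^{O(J)}x'_e$ and $f'_e\le2^{O(J)}x_e$, so the expected loss at a vertex is at most $2^{O(J)}N^{-1/4}$.

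Divide the weights by $n_0$, and round them down to multiples of a sufficiently small fixed power of $1/N$. The edges of positive weight, directed by their labels, are the real dense arcs. At each vertex, one dummy arc makes up any remaining weight.
\end{proof}

This completes the plan. It is a constant number of local constructions on top of Lemma~\ref{lem:slack}, and $\bar s_e$ is found by enumerating the seeds of one part. So a walker with $O(\log N)$ memory computes it.

Write $w_e$ for the weight of an arc $e$. An arc of scale $a$ has $w_e\ge2^{-O(a)}$, and at each of its ends there are $2^{O(a)}$ arcs of the same time. By \eqref{eq:zs} and Lemma~\ref{lem:dense}, the real arcs at any vertex have expected total weight $1-N^{-\Omega(1)}$.

\subsection{A randomized algorithm for executing the plan}

\begin{lemma}\label{lem:exec}
For every fixed plan constructed above, a randomized walker with $O(\log N)$ memory computes a set of vertex-disjoint arcs that contains each arc $e$ with probability at least $w_e$.
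\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Construct the plan, apply Lemma~\ref{lem:exec} with an independent seed, and output the real arcs. A vertex is matched with probability at least the expected weight of its real arcs, which is $1-N^{-\Omega(1)}$.
\end{proof}

We now prove Lemma~\ref{lem:exec}, and begin with the seeds. Let $B$ be a large constant. Each $t$-block has a seed $(W,R)$, where $W,R\in(\Z/2^{Bt})^2$. The seed of the root is uniform.

Read the top $B$ bits of the two coordinates of $W$ as sixteen independent words $g_1,g'_1,\dots,g_8,g'_8$. Their length is a constant for which the factor in \eqref{eq:cov} is at most $\rho^4/8$. The $i$th child of the block receives the seed
\[
(g_iW,\;g'_iR)\bmod 2^{B(t-1)} .
\]

\begin{obs}\label{obs:seed}
The seed of every block is uniform. Within a $t$-block the following hold, for any $s<t$.
\begin{enumerate}
\item[(a)] Events determined by the seeds of two different children have covariance at most $\rho^4/8$ in absolute value.
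\item[(b)] If the variables $F_i$ are determined by the seeds of distinct $s$-blocks, then $\Var\sum_iF_i\le2^{t-s}\sum_i\Var F_i$.
\item[(c)] The top $B(t-s)$ bits of the coordinates of $R$ are independent of the seeds of all the $s$-blocks together. We call them the \emph{fresh bits} of $(s,t]$.
\end{enumerate}
\end{obs}

\begin{proof}
The words are independent of $(W,R)\bmod2^{B(t-1)}$ and act on it by permutations. This gives uniformity, and (a) follows from \eqref{eq:cov}. By the same inequality, the variance of a sum over eight children is at most twice the sum of the variances. Induction gives (b). For (c), affine maps commute with reduction, and all words are read from $W$ or its images. So the seeds of the $s$-blocks are functions of $W$ and $R\bmod2^{Bs}$.
\end{proof}

The algorithm maintains a set of \emph{present} arcs. A vertex is \emph{free} if it has no present arc. The state at a time means the state after all operations of that time.

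\paragraph{Insertion.} The arcs of time $t$ and scale $a$ are decided from the state at time $s=t-a$, using the fresh bits of $(s,t]$ in their $t$-block.
\begin{itemize}
\item A bulk arc is inserted if both ends were free.
\item A dense arc $e$ is marked with probability $32w_e/\rho^4$ by a hash function. It is inserted if it is marked, no adjacent arc of time $t$ is marked, and both ends were free.
\item Each source of drain arcs that was free picks one of its $K$ arcs by a hash function. The key is the part of its address on the times $(s,t]$. The arc is inserted if no other source picks an arc with the same target.
\end{itemize}
No arc at these vertices has a time in $(s,t)$. The target of a drain arc has no earlier arcs at all, and the bulk arcs of one time are disjoint. So the present arcs are always disjoint.

\paragraph{Trimming.} Insertion makes an arc somewhat too likely, and we correct this gradually. Let $e$ have time $t$ and scale $a$. Put $t_{-1}=t$, and for $i\ge0$ put
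\[
t_i=t+2^ia,\qquad\eta_i=\rho^{8\cdot2^ia},\qquad \zeta_i=(1+\eta_i/2)w_e .
\]
At each time $t_i\le T$ we do the following. Let $X$ indicate that $e$ was present at time $t_{i-1}$. It is a function of the seed of its $t_{i-1}$-block. Let $\hat\mu$ be the average of this function over the images of that seed under all pairs of words of length $O(2^ia)$. By Fact~\ref{fact:exp}, we can choose the length so that
\[
\E|\hat\mu-\E X|\le w_e^2\eta_i/8 .
\]
If $e$ is present, keep it with probability $\min(1,\zeta_i/\hat\mu)$, and remove it otherwise. This coin uses the fresh bits of $(t_{i-1},t_i]$. For large $B$, they realize the probability within $w_e\eta_i/8$.

By induction, the state of a vertex or an arc at time $t$ is a function of the seed of its $t$-block. So these rules are well defined.

\begin{lemma}\label{lem:marg}
Let $e$ have time $t$ and scale $a$, and let $P_e(t')$ be the probability that it is present at time $t'\ge t$.
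\begin{enumerate}
\item[(i)] $P_e(t')\ge w_e$.
\item[(ii)] If $t'\ge t+a$, then $P_e(t')\le(1+\rho^{4(t'-t)})w_e$.
\item[(iii)] If $e$ is a drain arc of age $\alpha$, then $P_e(t')\le\rho^\alpha/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the time $t$ of the arc. It suffices to prove (iii) and
\begin{equation}\label{eq:start}
P_e(t)\ge(1+\eta_0)w_e .
\end{equation}
To see this, suppose that $\E X\ge\zeta_i$ before trimming step $i$. The function $\nu\mapsto\min(1,\zeta_i/\nu)$ is $(1/\zeta_i)$-Lipschitz. By Observation~\ref{obs:seed}(c), the coin is independent of $X$ and $\hat\mu$. Hence $|P_e(t_i)-\zeta_i|\le w_e\eta_i/4$, and so
\[
\zeta_{i+1}\le P_e(t_i)\le(1+\eta_i)w_e .
\]
This gives (i) and (ii).

Let $s=t-a$. A vertex is free at time $s$ with probability $y-o$. Here $y$ is $1$ minus the weight of its arcs up to time $s$, and the \emph{overshoot} $o\ge0$ is the sum of $P_f(s)-w_f$ over these arcs $f$.

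Consider an end of $e$. The spacing of the times ensures that (ii) applies at time $s$ to each of its earlier arcs, with one possible exception. An $A_\beta$-vertex of shell $j$ may have incoming drain arcs of scale $\beta n_0>s-\tau_j$. By (iii) and \eqref{eq:rho}, their total overshoot is at most
\begin{equation}\label{eq:over}
C_\beta\rho^{\beta'}\le\rho^\beta/10 .
\end{equation}

\emph{Bulk and dense arcs.} At either end, $y\ge\rho^2$ and $o\le\rho^4+\rho^2/10$. So each end is free with probability at least $\rho^2/2$. The ends of a real arc lie in different children of their $t$-block. By Observation~\ref{obs:seed}(a), both are free with probability at least $\rho^4/8$. This bound also holds for a dummy arc.

For a bulk arc, $\rho^4/8\ge2w_e$. For a dense arc, given that it is marked, an adjacent arc is marked with probability at most $64/(\rho^4n_0)=1/2$. The marks are independent of the state, so the arc is inserted with probability at least $2w_e$. Thus \eqref{eq:start} holds in both cases.

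\emph{Drain arcs.} Let $e$ have age $\alpha$, source $u$ in shell $j$, and target $v$. At $u$ we have $y=\rho^\alpha$. This gives (iii).

The previous age, if there is one, is at most $3\alpha/4$. So every earlier arc at $u$ has time at most $s-a$, and the arcs covered by (ii) have total overshoot at most $\rho^{4a}$. Since $s-\tau_j=7\alpha n_0$, the exception \eqref{eq:over} occurs only with $\beta>7\alpha$. Hence $u$ is free with probability at least $\rho^\alpha-\rho^{2\alpha}$.

Let $Z$ be the number of free sources with an arc to $v$. There are at most $KC_\alpha$ such sources, and they lie in distinct $s$-blocks. Thus $\E Z\le KC_\alpha\rho^\alpha$, and $\Var Z\le2^aKC_\alpha$ by Observation~\ref{obs:seed}(b). Since $K=4^a$,
\[
\Pr[Z>2KC_\alpha\rho^\alpha]\le2^{-a}\rho^{-2\alpha}\le\rho^{2\alpha}.
\]
These sources have distinct keys. Their picks are therefore pairwise independent, and they are independent of the state. Using \eqref{eq:rho}, we get
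\[
P_e(t)\ge(\rho^\alpha-2\rho^{2\alpha})\cdot\frac1K\cdot(1-2C_\alpha\rho^\alpha)
\ge\frac{\rho^\alpha-\rho^{\alpha'}/2}K\ge(1+\eta_0)w_e .
\]
A dummy arc has no collisions, so the same bound holds for it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exec}]
Output the arcs present at time $T$. By Lemma~\ref{lem:marg}(i), only the memory bound remains.

Give rank $t$ to the tests whether a vertex is free, or an arc is present, at time $t$. During such a test, one shared register holds the seed of the current $t$-block. To pass to an $s$-block inside it, we apply the words in place, and push the address digits and the discarded top bits on the stack. This retains $O(t-s)$ bits and is undone on return. Queries to the plan and arithmetic on long numbers make no calls to these tests, so they share one work area of $O(\log N)$ bits.

To test whether a vertex is free at time $t$, we examine its arcs one at a time. Consider an arc of time $t^*\le t$ and scale $a$. We name it by $t-t^*$ and an index of $O(a)$ bits, and we evaluate its last operation up to time $t$. That operation reads the state at a time $s$ with
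\[
t-s\ge\max\big(a,(t-t^*)/2\big).
\]
If the operation is the insertion, we inspect arcs of time $t^*$ within constant distance, and retain $O(a)$ bits for ports and hashing. If it is trimming step $i$, we retain a pair of words, a counter and a coin. These take $O(2^ia)=O(t-t^*)$ bits.

In all cases we retain $O(t-s)$ bits during a call of rank $s$. By Observation~\ref{obs:stack}, the memory is $O(T)=O(\log N)$.
\end{proof}

\section{Discussion on Maximal Independent Sets}\label{sec:disc}

Theorem~\ref{thm:main} places maximal matching in logarithmic space. We have not tried to optimize the constants, and the resulting polynomial running time has a very large exponent.

Does the same bound hold for maximal independent sets? Our proof does not show this. It uses two properties of matchings. First, different blocks can work separately, because an edge between them may simply be left unused. For an independent set, such an edge is a conflict and cannot be ignored. Second, the probability that a vertex is matched is the sum of the probabilities of its edges, so it is enough to control one edge at a time. The probability that a vertex is dominated depends on the joint distribution of its neighbors. We leave open whether a maximal independent set can be computed deterministically in $O(\log n)$ space.

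\end{document}
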